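\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainone}{Theorem \ref{thm:limit}}
\newtheorem*{maintwo}{Theorem \ref{thm:expectation}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}

\title[Invariant expectations and limits of amenable subgroups]{Invariant expectations and non-amenable limits of amenable subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a compactly generated, totally disconnected, locally compact group in which a sequence of amenable closed subgroups converges, in the Chabauty topology, to a non-amenable subgroup. This answers a question of Caprace and Monod. A weak-* limit of averaging operators, analogous to the invariant expectations of Douglas and Nowak, then shows that relative amenability does not imply amenability. It also shows that all bounded cohomology classes of positive degree with dual coefficients can vanish on a non-amenable discrete subgroup.
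\end{abstract}

\maketitle

\section{Introduction}

The closed subgroups of a locally compact group $G$ form a compact space $\Sub(G)$ in the Chabauty topology. If $G$ is discrete then a limit of amenable subgroups is amenable, because each of its finitely generated subgroups lies in one of them. In general the generators of the limit are only approximated, and this argument breaks down. Caprace and Monod asked whether the amenable subgroups nevertheless always form a closed subset of $\Sub(G)$ \cite{cm}. The question opens their problem list \cite[Problem 1.1]{cm-problems} and is recorded as unsolved in the recent paper \cite[Appendix B]{monod-gelfand}.

To study it they introduced a weaker property, which does pass to limits. A closed subgroup of $G$ is \emph{relatively amenable} if it fixes a point in every non-empty convex compact $G$-space. They proved that relative amenability implies amenability when $G$ is discrete or amenable at infinity, and that this implication survives many group-theoretic constructions \cite[Theorem 2]{cm}. Wesolek proved it for all groups built from compact, discrete and connected groups by extensions and directed unions of open subgroups \cite{wesolek}. Whether it can ever fail remained open, see \cite[Question 1.4(2)]{wesolek}. For subgroups of \'etale groupoids, amenability is known not to be a closed condition \cite{boldrini}.

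Relative amenability has a parallel in the work of Douglas and Nowak \cite{dn}. They characterized exact groups by the existence of an \emph{invariant expectation}. This is an equivariant operator with values in $\ell_\infty(G)$, obtained as a weak-* limit of averaging operators. They showed that it can replace an invariant mean when one averages bounded cocycles, even though the group need not be amenable. The analogous object for a closed subgroup $H\le G$ is a positive, unital, $G$-equivariant operator $L_\infty(G)\to L_\infty(G/H)$, which we call an invariant expectation for the pair $(G,H)$. Such an operator exists exactly when $H$ is relatively amenable. One obtains it as a weak-* limit as soon as arbitrarily small perturbations of the generators of $H$ generate amenable groups. Our main result is that this can happen for a non-amenable $H$.

\begin{theorem}\label{thm:limit}
There exist a compactly generated, second countable, totally disconnected, locally compact group $G$, elements $\tau,g\in G$ and a sequence $\kappa_n\to 1$ in $G$ such that
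\begin{enumerate}
\renewcommand{\labelenumi}{\normalfont{(\alph{enumi})}}
\item each group $A_n=\langle \tau,g\kappa_n\rangle$ is elementary amenable, and
\item the subgroup $H=\langle\tau,g\rangle$ is discrete and non-amenable.
\end{enumerate}
In particular, the set of amenable closed subgroups of $G$ is not closed in $\Sub(G)$.
\end{theorem}

The group $G$ acts on words whose letters carry an extra bit, and a compact open subgroup flips the bits. The group $H$ is the first term of a sequence $H_1,H_2,\dots$, in which $H_j$ embeds in an iterated wreath product of copies of $H_{j+1}$. The flip $\kappa_n$ makes the bits record the parity of certain translations in $H_{n+1}$. As a result only even translations survive at that level, and this ends the recursion. For $H$ itself the recursion never ends. We prove that it is non-amenable by bounding the density of finite subgraphs of a Cayley graph of $H_j$ by the corresponding density for $H_{j+1}$, with an error which is summable in $j$.

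By Johnson's theorem \cite{johnson}, a group is amenable if and only if its bounded cohomology with dual coefficients vanishes in positive degrees. Averaging as in \cite{dn} shows that the classes which come from $G$ do not detect the non-amenability of $H$. By a \emph{dual $G$-module} we mean the dual of a Banach space with a continuous isometric linear action of $G$.

\begin{theorem}\label{thm:expectation}
The pair $(G,H)$ of Theorem \ref{thm:limit} admits an invariant expectation. Thus $H$ is relatively amenable in $G$, but not amenable. Moreover, the restriction map $H^m_{cb}(G,\E)\to H^m_b(H,\E)$ is zero for every dual $G$-module $\E$ and every $m\ge1$.
\end{theorem}

The idea of \cite{dn} enters in the cohomological part of Theorem \ref{thm:expectation}. The construction of $G$ draws on other sources. Recursively defined generators go back to Grigorchuk \cite{grigorchuk}, and wreath products indexed by $\ZZ$ and extended by the shift appear in the work of Hall \cite{hall} and Brin \cite{brin}. The topology on $G$ is defined as for Neretin's groups \cite{neretin}. Passing from a finite subgraph of a wreath product to subgraphs of its factors is a method used by Erschler \cite{erschler}. Standard combinatorial tools are credited where they are used.

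\tableofcontents

\section{Words, sections and topologies}

For each $j\ge1$, called a level, we put
$$q_j=2^{j+7},\quad \delta_j=1/q_j,\quad k_j=q_j^6-1,\quad R_j=q_j^{20},\quad N_j=2k_jR_j,\quad L_j=q_j^{31},$$
$$D_j=\{d\text{ odd}: 2k_j<d<2k_j(q_j+2)\},\qquad I_j=\{1,\dots,k_j(R_j+1)\}.$$
When the level is fixed we omit the index $j$.

\subsection{Two auxiliary sequences}\label{sec:sequences}

Fix a level. Let $\zeta$ generate the multiplicative group of the field with $k+1$ elements, which has characteristic $2$. Define $\lambda:\ZZ\to\{0,1\}$ by $\lambda(d)=\Tr(\zeta^d)$, where $\Tr$ is the trace to the prime field. The first lemma expresses the classical autocorrelation property of this sequence \cite{golomb}.

\begin{lemma}\label{lem:correlation}
Let $\beta,\beta'\subseteq\ZZ$ be arithmetic progressions of length $k$ and difference $2$, and let $a_b\in[-1,1]$ for $b\in\beta'$. Then
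$$\#\Big\{c\in\beta:\ \sum_{b\in\beta'}(-1)^{\lambda(c-b)}a_b>\delta k\Big\}\le 2q^2.$$
\end{lemma}

\begin{proof}
Since $k$ is odd, $\beta$ and $\beta'$ are complete systems of residues modulo $k$. For distinct $b,b'\in\beta'$ the element $\zeta^c(\zeta^{-b}+\zeta^{-b'})$, $c\in\beta$, therefore runs over all non-zero elements of the field. Hence $\sum_{c\in\beta}(-1)^{\lambda(c-b)+\lambda(c-b')}=-1$, and
$$\sum_{c\in\beta}\Big(\sum_{b\in\beta'}(-1)^{\lambda(c-b)}a_b\Big)^2=(k+1)\sum_b a_b^2-\Big(\sum_b a_b\Big)^2\le 2k^2.$$
The claim follows from Markov's inequality.
\end{proof}

We also view $\lambda$ as an element of $\ZZ^D$. Let $\mu$ be the distribution of
$$\theta=2\xi+\varepsilon\lambda\in\ZZ^D,$$
where $\xi\in\{0,\dots,L-1\}^D$ and $\varepsilon\in\{0,1\}$ are uniform and independent. The next lemma is a variant of the abelian case of the Alon--Roichman theorem \cite{ar}.

\begin{lemma}\label{lem:theta}
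There exist $\varepsilon_i\in\{0,1\}$ and $\theta_i\in\ZZ^D$, for $i\in I$, such that
\begin{equation}\label{eq:parity}
\theta_i(d)\equiv\varepsilon_i\lambda(d)\pmod 2\qquad\text{for all } d\in D,
\end{equation}
and such that the following holds. Let $\nu$ be the average of the point masses at
$$\Theta_i=(\theta_i,\dots,\theta_{i+k-1})\in(\ZZ^D)^k,\qquad 1\le i\le N/2.$$
Then the Fourier transforms of $\nu$ and $\mu^{\otimes k}$ differ everywhere by at most $\delta^2$.
\end{lemma}

\begin{proof}
Choose $\theta_i=2\xi_i+\varepsilon_i\lambda$ independently as above, so that \eqref{eq:parity} holds. The dual group of $(\ZZ^D)^k$ is a torus $(\RR/\ZZ)^\Delta$ with $\Delta=k^2(q+1)\le q^{14}$.

Fix a character. Split the indices $1\le i\le kR$ into $k$ residue classes modulo $k$. In each class the $R$ vectors $\Theta_i$ are independent with distribution $\mu^{\otimes k}$. We apply Hoeffding's inequality, with deviation $\delta^2/4$, to the real and imaginary parts in each class. It shows that the two transforms differ at this character by more than $\delta^2/2$ with probability at most $4k\exp(-R\delta^4/32)$. The probability that this happens at some point of the grid of mesh $q^{-48}$ is at most
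$$4k\,q^{48\Delta}\exp(-q^{16}/32)\le\exp\big(q^{14}(49\log q-q^2/32)\big)<1,$$
since $q\ge256$. Fix an outcome for which it does not happen.

Both measures are supported in $[0,2L)^\Delta$. Replacing a character by a nearest grid point thus changes each transform by at most $4\pi L\Delta q^{-48}\le\delta^2/4$.
\end{proof}

We fix such sequences at every level and denote them by $\varepsilon_{j,i}$ and $\theta_{j,i}$ when the level matters. They will be used through the following form of the expander mixing lemma.

\begin{lemma}\label{lem:mixing}
Let $(\ZZ^D)^k$ act on a set $Y$, and let $\B\subseteq Y$ satisfy
$$\mu^{\otimes k}\{\Theta: (-\Theta)\cdot y\in\B\}\le\delta^4\qquad\text{for every }y\in Y.$$
Let $X$ be a finite set and $z:X\to Y$ a map. For $1\le i\le N/2$ let $X_i\subseteq X$, and let $f_i:X_i\to X$ be an injection with $z(f_i(x))=\Theta_i\cdot z(x)$. Then
$$\sum_i\#\{x\in X_i: z(x)\in\B\}\le\delta^2N|X|.$$
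\end{lemma}

\begin{proof}
Put $F(y)=|z^{-1}(y)|^{1/2}$, so that $\Vert F\Vert_2^2=|X|$. For a finitely supported measure $\omega$ on $(\ZZ^D)^k$ write $(P_\omega F)(y)=\sum_\Theta\omega(\Theta)F(\Theta\cdot y)$. By injectivity,
$$\#\{x\in X_i:z(x)=y\}\le\min\big(F(y)^2,F(\Theta_i\cdot y)^2\big)\le F(y)F(\Theta_i\cdot y).$$
The sum in question is therefore at most $\frac N2\langle 1_\B F,P_\nu F\rangle$. By Lemma \ref{lem:theta} and the spectral theorem, $\Vert P_\nu-P_{\mu^{\otimes k}}\Vert\le\delta^2$ on $\ell_2(Y)$. By the Cauchy--Schwarz inequality,
$$\Vert 1_\B P_{\mu^{\otimes k}}F\Vert_2^2\le\sum_{y\in Y}F(y)^2\,\mu^{\otimes k}\{\Theta:(-\Theta)\cdot y\in\B\}\le\delta^4|X|.$$
Hence $\langle 1_\B F,P_\nu F\rangle\le2\delta^2|X|$.
\end{proof}

\subsection{The group $G$}

Let $\Lambda_j=\bigoplus_{m\ge j}\ZZ e_m$. The \emph{level} of a non-zero $b\in\Lambda_j$ is the index $m$ of its first non-zero coordinate. Let $B_j$ be the set of non-zero $b\in\Lambda_j$ for which this coordinate lies in $-D_m$. Let $W_j$ be the countable set of all finite words
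$$a\,(b_1,v_1)\cdots(b_r,v_r),\qquad r\ge0,\quad a\in\Lambda_j,\quad b_s\in B_j,\quad v_s\in\{0,1\}.$$
The $v_s$ are called \emph{bits}. We write $o$ for the word consisting of the single letter $0$, and $w$ for an arbitrary, possibly empty, final segment of a word.

We define three permutations of $W_j$. Words which are not mentioned are fixed.
\begin{itemize}
\item $\tau_j$ sends $a\,w$ to $(a+e_j)\,w$.
\item $u_j$ exchanges $0\,(b,0)\,w$ and $b\,w$, for every $b\in B_j$.
\item $y_j$ sends $(2ie_m)\,(b,v)\,w$ to $(2ie_m)\,(b+\theta_{m,i}(d)e_{m+1},v)\,w$ whenever $m\ge j$, $i\in I_m$, and $b$ has level $m$ and $m$-th coordinate $-d$.
\end{itemize}
The permutations $u_j$ and $y_j$ have disjoint supports and fix $o$. Put
$$g_j=u_jy_j,\qquad H_j=\langle\tau_j,g_j\rangle\le\Sym(W_j).$$

For $f:W_j\to\{0,1\}$ the \emph{flip} $\varphi_f$ is the permutation of $W_j$ which replaces each bit $v_s$ of a word by
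$$v_s+f\big(a\,(b_1,v_1)\cdots(b_{s-1},v_{s-1})\big)\pmod 2.$$
We have $\varphi_f\varphi_{f'}=\varphi_{f'+f\circ\varphi_{f'}}$, so the flips form a group. The map $f\mapsto\varphi_f$ is a continuous injection for the topologies of pointwise convergence, so this group is profinite and metrizable.

Two kinds of flips will be needed, and we use the same symbols for them on every $W_j$. The flip $\kappa_0$ is given by the indicator function of $o$. For $n\ge j$ the flip $\kappa_n$ is given by the function which equals $\varepsilon_{n,i}$ on the one-letter word $2ie_n$, $i\in I_n$, and vanishes elsewhere.

\begin{definition}
Let $K$ be the group of flips of $W_1$. We define $G=\langle K,\tau_1,g_1\rangle\le\Sym(W_1)$ and $H=H_1$.
\end{definition}

\begin{lemma}\label{lem:topology}
The group $G$ has a group topology in which $K$ is a compact open subgroup. In this topology $H$ is discrete and $\kappa_n\to1$.
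\end{lemma}

\begin{proof}
The definitions give $x\varphi_fx^{-1}=\varphi_{f\circ x^{-1}}$ for $x=\tau_1$ and for $x=y_1$. The same formula holds for $x=u_1$ provided that $f(o)=0$. Thus $\tau_1$ normalizes $K$, and $g_1$ normalizes the open subgroup $\{\varphi_f:f(o)=0\}$. Conjugation is continuous for pointwise convergence. It follows that $xUx^{-1}\cap K$ is open in $K$ for every $x\in G$ and every open subgroup $U\le K$. So the open subgroups of $K$ form a base at the identity for a group topology on $G$.

The flip $\kappa_n$ moves only words whose first letter is a positive multiple of $e_n$. Hence $\kappa_n\to1$.

Elements of $H$ preserve the number of bits equal to $1$ in a word. If $f\neq0$, take a shortest word on which $f$ equals $1$ and append a letter $(b,0)$ to it. The flip $\varphi_f$ changes exactly the last bit of the resulting word, so $\varphi_f\notin H$. Thus $H\cap K=\{1\}$.
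\end{proof}

In particular, $G$ is totally disconnected, locally compact, compactly generated and second countable.

\subsection{Addresses and sections}\label{sec:sections}

Fix a level $j$. We write $\tau=\tau_j$ and $g=g_j$, and we use a prime for the objects $\tau'$, $g'$, $H'$, $W'$, $N'$ of level $j+1$.

Cut a word of $W_j$ before each letter $(b,v)$ with $b$ of level $j$, and separate the $j$-th coordinate from the first letter of each piece. This identifies $W_j$ with the set of all strings
\begin{equation}\label{eq:strings}
c\,\eta_0\,(d_1,v_1)\,\eta_1\cdots(d_r,v_r)\,\eta_r,
\end{equation}
where $r\ge0$, $c\in\ZZ$, $d_s\in D$, $v_s\in\{0,1\}$ and $\eta_s\in W'$. Here $c,-d_1,\dots,-d_r$ are the separated coordinates.

An \emph{address} is a string \eqref{eq:strings} with the last entry $\eta_r$ deleted. Its \emph{height} is $c-d_1-\dots-d_r$. We write $[c]$ for the address $c$, and $[c,d,v]$ for the address $c\,o\,(d,v)$. The \emph{cone} of an address $\alpha$ is the set of strings $\alpha\,\eta\,w$ which begin with $\alpha$. Two cones meet only if one address extends the other, and a proper extension has strictly smaller height.

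For $\sigma\in\Sym(W')$ let $\sigma_\alpha$ be the permutation $\alpha\,\eta\,w\mapsto\alpha\,(\sigma\eta)\,w$, supported on the cone of $\alpha$. For distinct addresses $\alpha,\alpha'$ \emph{of the same height} let $t(\alpha,\alpha')$ exchange $\alpha\,\eta\,w$ and $\alpha'\,\eta\,w$. We call it a \emph{transposition}.

In these coordinates $\tau$ adds $1$ to $c$. In the definitions of $u_j$ and $y_j$, separate the letters $b$ of level $j$ from those of higher level. This gives
\begin{equation}\label{eq:recursion}
g=g'_{[0]}\ \prod_{d\in D}t\big([-d],[0,d,0]\big)\ \prod_{i\in I,\ d\in D,\ v\in\{0,1\}}\big(\tau'^{\,\theta_i(d)}\big)_{[2i,d,v]}.
\end{equation}
The product is finite. Its factors have pairwise disjoint supports, because $g'$ fixes $o$.

Every string is uniquely of the form $\alpha\,\eta$, with $\alpha$ an address and $\eta\in W'$. By \eqref{eq:recursion}, $H_j$ permutes the sets $\alpha W'$ and so acts on addresses. Moreover, for $x\in H_j$ and an address $\alpha$ there is an element $x|_\alpha\in H'$, the \emph{section arriving at $\alpha$}, such that
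$$x\big((x^{-1}\alpha)\,\eta\big)=\alpha\,(x|_\alpha\eta).$$
Sections satisfy $(x_1x_2)|_\alpha=x_1|_\alpha\cdot x_2|_{x_1^{-1}\alpha}$. Since $g$ preserves heights and $\tau$ raises them by one, there is a homomorphism
$$\chi_j:H_j\to\ZZ,\qquad\chi_j(\tau)=1,\quad\chi_j(g)=0.$$

For $c\in\ZZ$, $d\in D$ and $x\in H_j$ we put
$$\gamma_c=\tau^cg\tau^{-c},\qquad r_c(x)=x|_{[c]},\qquad s_{c,d}(x)=x|_{[c,d,0]}.$$

\begin{lemma}\label{lem:sections}
For $x\in H_j$, $b,c\in\ZZ$, $d\in D$ and $i\in I$ we have
\begin{enumerate}
\renewcommand{\labelenumi}{\normalfont{(\alph{enumi})}}
\item $r_c(\gamma_cx)=g'\,r_c(x)$,
\item $r_b(\gamma_cx)=r_b(x)$ if $b\ne c$ and $c-b\notin D$,
\item $r_{c-d}(\gamma_cx)=s_{c,d}(x)$, and
\item $s_{c,d}(\gamma_{c-2i}\,x)=\tau'^{\,\theta_i(d)}s_{c,d}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugate \eqref{eq:recursion} by $\tau^c$. We see that $\gamma_c$ fixes $[c]$ with section $g'$. It fixes $[b]$ with trivial section when $b$ is as in (b), and it sends $[c,d,0]$ to $[c-d]$ with trivial section. Likewise $\gamma_{c-2i}$ fixes $[c,d,0]$ with section $\tau'^{\,\theta_i(d)}$. Now apply the product rule.
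\end{proof}

\section{Amenability of the approximating subgroups}

We first show that one step of the recursion preserves elementary amenability.

\begin{lemma}\label{lem:wreath}
Fix a level $j$ and an integer $p\ge1$. Let $S_h\le\Sym(W_{j+1})$, $h\in\ZZ$, be elementary amenable groups with $S_{h+p}=S_h$. Let $P\le\Sym(W_j)$ be generated by $\tau_j^p$, all transpositions, and all $\sigma_\alpha$ with $\alpha$ of height $h$ and $\sigma\in S_h$, for $h\in\ZZ$. Then $P$ is elementary amenable.
\end{lemma}

\begin{proof}
Let $P_h$ be generated by the transpositions and the elements $\sigma_\alpha$ which belong to addresses of height $h$. The cones of these addresses are disjoint. So $P_h$ has a normal subgroup which is a direct sum of copies of $S_h$, and the quotient is a group of finitely supported permutations. Hence $P_h$ is elementary amenable.

Let $h'>h$, let $x$ be one of the generators of $P_{h'}$, and let $\alpha$ have height $h$. Either $\alpha$ properly extends one of the addresses defining $x$, or $x$ fixes the cone of $\alpha$ pointwise. In both cases there is an address $x\alpha$ of height $h$ such that $x(\alpha\,\eta\,w)=(x\alpha)\,\eta\,w$ for all $\eta$ and $w$. Therefore
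$$x\sigma_\alpha x^{-1}=\sigma_{x\alpha},\qquad x\,t(\alpha,\alpha')\,x^{-1}=t(x\alpha,x\alpha'),$$
and $P_{h'}$ normalizes $P_h$.

It follows that $\langle P_h:|h|\le m\rangle$ has a finite subnormal series whose factors are quotients of the groups $P_h$. It is thus elementary amenable, and so is the union of these groups over $m$. This union is normal in $P$, with cyclic quotient.
\end{proof}

The recursion stops if only even translations are available.

\begin{lemma}\label{lem:even}
For every $j$ the group $Q_j=\langle\tau_j^2,g_j,\kappa_0\rangle\le\Sym(W_j)$ is elementary amenable.
\end{lemma}

\begin{proof}
On $W_{j+1}$, the elements $u_{j+1}$ and $\kappa_0$ permute every triple of words
$$b\,w,\qquad 0\,(b,0)\,w,\qquad 0\,(b,1)\,w$$
in the same way, and they fix all other words. So they generate a copy of $\Sym(3)$. Its support is disjoint from that of $y_{j+1}$. Hence $\langle g',\kappa_0\rangle$ is contained in $\Sym(3)\times\langle y_{j+1}\rangle$ and is virtually cyclic.

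On $W_j$ we have
$$\kappa_0=(\kappa_0)_{[0]}\prod_{d\in D}t\big([0,d,0],[0,d,1]\big).$$
The addresses $[2i,d,v]$ in \eqref{eq:recursion} have odd height, since $d$ is odd. Thus $Q_j$ is contained in the group of Lemma \ref{lem:wreath} with $p=2$, where $S_h=\langle g',\kappa_0\rangle$ for even $h$ and $S_h=\langle\tau'\rangle$ for odd $h$.
\end{proof}

\begin{proposition}\label{prop:amenable}
For $1\le j\le n$ the group $A_{n,j}=\langle\tau_j,g_j\kappa_n\rangle\le\Sym(W_j)$ is elementary amenable.
\end{proposition}

\begin{proof}
We argue by downward induction on $j$. Let first $j=n$. A word has first letter $2ie_n$ if and only if, in \eqref{eq:strings}, $c=2i$ and $\eta_0$ has first letter $0$. Its first bit lies in $\eta_0$ if $\eta_0\neq o$, and otherwise it is $v_1$. By \eqref{eq:recursion},
\begin{equation}\label{eq:perturbed}
g\kappa_n=\Big(g'_{[0]}\ \prod_{d\in D}t\big([-d],[0,d,0]\big)\prod_{i\in I,\ \varepsilon_i=1}(\kappa_0)_{[2i]}\Big)\,\tilde y,
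\end{equation}
where $\tilde y$ is supported on the cones of the addresses $[2i,d,v]$ and acts by
$$[2i,d,v]\,\eta\,w\longmapsto[2i,d,\tilde v]\,\big(\tau'^{\,\theta_i(d)}\eta\big)\,w,\qquad \tilde v\equiv v+\varepsilon_i\pmod 2.$$

Let $\Psi\in\Sym(W_n)$ replace $\eta_s$ by $\tau'^{\,-v_s\lambda(d_s)}\eta_s$ in \eqref{eq:strings}, for every $s\ge1$. Clearly $\Psi$ commutes with $\tau$ and with all $\sigma_{[c]}$. It also commutes with $t([-d],[0,d,0])$, because the bit which this transposition inserts or deletes is $0$. So $\Psi$ commutes with the bracket in \eqref{eq:perturbed}. The conjugate $\Psi\tilde y\Psi^{-1}$ is given by the same formula as $\tilde y$, with the exponent $\theta_i(d)$ replaced by
$$\theta_i(d)+(v-\tilde v)\lambda(d).$$
This number is even by \eqref{eq:parity}. Hence $\Psi\tilde y\Psi^{-1}$ is a finite product of transpositions and of powers of elements $(\tau'^{\,2})_\alpha$. Consequently $\Psi A_{n,n}\Psi^{-1}$ lies in the group of Lemma \ref{lem:wreath} with $p=1$ and $S_h=Q_{n+1}$. By Lemma \ref{lem:even}, $A_{n,n}$ is elementary amenable.

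Now let $j<n$. On $W_j$ we have
$$\kappa_n=(\kappa_n)_{[0]}\prod_{i\in I_n,\ \varepsilon_{n,i}=1}\ \prod_{d\in D_j}t\big(0\,(2ie_n)\,(d,0),\ 0\,(2ie_n)\,(d,1)\big),$$
where $2ie_n$ is a one-letter word of $W_{j+1}$. The factors in \eqref{eq:recursion} commute. So $g\kappa_n$ is a finite product of $(g'\kappa_n)_{[0]}$, transpositions, and powers of elements $\tau'_\alpha$. Thus $A_{n,j}$ lies in the group of Lemma \ref{lem:wreath} with $p=1$ and $S_h=A_{n,j+1}$.
\end{proof}

\section{Non-amenability of the limit}

An \emph{edge of level $j$} is a pair $(x,c)$ with $x\in H_j$ and $0\le c<N_j$. Its \emph{tail} is $x$, its \emph{head} is $\gamma_cx$ and its \emph{class} is $c$. An edge is determined by its class together with its tail, and also by its class together with its head. For a set $E$ of edges let $X(E)$ be the set of their endpoints. Put
$$p_j=\tfrac34+32\delta_j.$$
Then $p_1=\frac78$ and $p_j=p_{j+1}+16\delta_j$, and $p_jN_j$ is an integer.

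\begin{proposition}\label{prop:density}
Every finite set $E$ of edges of level $j$ satisfies $|E|\le p_jN_j|X(E)|$.
\end{proposition}

The proof is by induction on $|E|$, simultaneously for all levels, and it occupies the next three subsections. If $E$ is disconnected as a graph, we add up the inequalities for its components. If all edges have the same class, then $|E|\le|X(E)|$. We therefore fix a level $j$ and a set $E$ with edges of at least two classes, and we assume the proposition for all smaller sets at all levels. We keep the notation of Section \ref{sec:sections} and write $X=X(E)$ and $p'=p_{j+1}$.

\subsection{Weights from the next level}

The induction hypothesis provides a way of dividing each edge between its two endpoints. The first step of the proof is Hakimi's orientation argument \cite{hakimi}.

\begin{lemma}\label{lem:weights}
For $0\le c<N$ there are functions $\ell_c^+,\ell_c^-:H'\to[0,1]$ such that
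\begin{enumerate}
\renewcommand{\labelenumi}{\normalfont{(\alph{enumi})}}
\item $\ell_c^+(r_c(x))+\ell_c^-(r_c(\gamma_cx))=1$ whenever $(x,c)\in E$, and
\item the function $\ell_c=\ell_c^++\ell_c^-$ satisfies, for every $a\in H'$,
$$\frac1{2L}\sum_{t=0}^{2L-1}\ell_c(\tau'^{\,t}a)\le p'+\delta.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=\{r_c(x):(x,c)\in E\}$. Then $|F|<|E|$. Consider the set of edges of level $j+1$
$$E_F=\{(\tau'^{\,i}a,i):a\in F,\ 0\le i<N'\}.$$
The head of $(\tau'^{\,i}a,i)$ is $\tau'^{\,i}g'a$, so $\chi_{j+1}$ takes the value $i+\chi_{j+1}(a)$ at both endpoints. On a connected subset of $E_F$ this value is constant, and so $a$ determines $i$. Thus connected subsets of $E_F$ have at most $|F|$ edges. Applying the induction hypothesis to components, we obtain $|E_0|\le p'N'|X(E_0)|$ for every $E_0\subseteq E_F$. By Hall's marriage theorem, each edge of $E_F$ can be assigned to one of its endpoints so that no vertex receives more than $p'N'$ edges.

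For $a\in F$ let $\ell_c^+(a)$ be the proportion of indices $i$ for which $(\tau'^{\,i}a,i)$ is assigned to its tail. Let $\ell_c^-(g'a)$ be the proportion for which it is assigned to its head. Extend both functions by zero. Then (a) follows from Lemma \ref{lem:sections}(a).

For any $a\in H'$, the number $N'\ell_c(a)$ counts the edges of $E_F$ which are assigned to $\tau'^{\,i}a$, where $i$ is the class of the edge. Hence $N'\sum_{t=0}^{2L-1}\ell_c(\tau'^{\,t}a)$ counts distinct edges, each assigned to one of the vertices $\tau'^{\,s}a$ with $0\le s<2L+N'$. This number is at most $p'N'(2L+N')$. Since $N'\le2(2q)^{26}\le q^{30}=\delta L$, we obtain (b).
\end{proof}

We put $\ell_c=0$ for $c<0$, and $\bar\ell_c(a)=\frac12\big(\ell_c(a)+\ell_c(\tau'a)\big)$. For an integer $n<R$ the $n$-th \emph{block} is the set of integers in $[2kn,2k(n+1))$. The blocks with $0\le n<R$ partition the set of classes. Each block is the union of two \emph{strips} $\beta(n,0)$ and $\beta(n,1)$, consisting of its even and its odd elements. The \emph{load} of a strip $\beta$ at $x\in H_j$ is
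$$m_\beta(x)=\frac1k\sum_{b\in\beta}\ell_b(r_b(x)).$$
By Lemma \ref{lem:weights}(a), the proposition would follow if all loads were at most $p_j$. This need not be the case. We will show instead that, apart from a few exceptions, a large load on one strip excludes about half of the edges of the other strip in the same block.

\subsection{Exceptional edges}

Let $J(n)$ be the set of the $q$ integers $n'$ with $2\le n-n'\le q+1$. If $c\in\beta(n,\pi)$, $n'\in J(n)$ and $b\in\beta(n',1-\pi)$, then $c-b\in D$. For a class $c\in\beta(n,\pi)$ and $s=(s_d)\in(H')^D$ we may therefore define
$$\Phi_c(s)=\max_{n'\in J(n)}\ \frac1k\sum_{b\in\beta(n',1-\pi)}\ell_b(s_{c-b}).$$
We define $\bar\Phi_c(s)$ in the same way, with $\bar\ell_b$ in place of $\ell_b$. Write $S_c(x)=(s_{c,d}(x))_{d\in D}$. By Lemma \ref{lem:sections}(c),
\begin{equation}\label{eq:release}
\Phi_c(S_c(x))=\max_{n'\in J(n)}m_{\beta(n',1-\pi)}(\gamma_cx).
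\end{equation}

The group $\ZZ^D$ acts on $(H')^D$ by $(\theta\cdot s)_d=\tau'^{\,\theta(d)}s_d$. Let $U_c=U_c^1\cup U_c^2$, where
\begin{align*}
U_c^1&=\{s:\bar\Phi_c(s)>p'+2\delta\},\\
U_c^2&=\{s:\Phi_c(s)>p'+3\delta\ge\Phi_c(\lambda\cdot s)\}.
\end{align*}

\begin{lemma}\label{lem:half}
For every $s\in(H')^D$ we have $\mu\{\theta:(-\theta)\cdot s\in U_c\}\le\frac12+\delta$.
\end{lemma}

\begin{proof}
Write $\theta=2\xi+\varepsilon\lambda$. A point and its translate by $\lambda$ cannot both lie in $U_c^2$. So for fixed $\xi$ at most one value of $\varepsilon$ gives $(-\theta)\cdot s\in U_c^2$, and this event has probability at most $\frac12$.

Now fix $\varepsilon$. Each of the $q$ averages which define $\bar\Phi_c((-\theta)\cdot s)$ is an average of $k$ independent random variables with values in $[0,2]$. The mean of each variable is the average of some $\ell_b$ over $2L$ consecutive points of a $\tau'$-orbit. By Lemma \ref{lem:weights}(b) it is at most $p'+\delta$. Chebyshev's inequality shows that $(-\theta)\cdot s\in U_c^1$ with probability at most $q/(k\delta^2)\le\delta$.
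\end{proof}

We call an edge $(x,c)\in E$, with $c$ in the strip $\beta$, \emph{crowded} if
$$\#\{b\in\beta:S_b(x)\in U_b\}>\big(\tfrac12+2\delta\big)k.$$

\begin{lemma}\label{lem:crowded}
At most $4\delta N|X|$ edges are crowded.
\end{lemma}

\begin{proof}
Fix a strip $\beta=\{c_0,c_0+2,\dots,c_0+2(k-1)\}$ of classes. Let $Y=((H')^D)^\beta$, with the coordinatewise action of $(\ZZ^D)^k$. Let $\B\subseteq Y$ consist of the points whose $b$-th coordinate lies in $U_b$ for more than $(\frac12+2\delta)k$ values of $b$. By Lemma \ref{lem:half}, independence and Chebyshev's inequality,
$$\mu^{\otimes k}\{\Theta:(-\Theta)\cdot y\in\B\}\le\frac1{4k\delta^2}\le\delta^4\qquad\text{for all }y\in Y.$$

Put $z(x)=(S_b(x))_{b\in\beta}$. Lemma \ref{lem:sections}(d) gives $z(\gamma_{c_0-2i}\,x)=\Theta_i\cdot z(x)$ for $1\le i\le N/2$. Let $e_\beta(x)$ be the number of edges of $E$ of the form $(x,c_0-2i)$ with $i\ge1$. We apply Lemma \ref{lem:mixing} with $X_i=\{x:(x,c_0-2i)\in E\}$ and $f_i(x)=\gamma_{c_0-2i}\,x$, and obtain
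$$\sum_{x\in X,\ z(x)\in\B}e_\beta(x)\le\delta^2N|X|.$$
So at most $\delta|X|$ vertices satisfy both $z(x)\in\B$ and $e_\beta(x)\ge\delta N$. There are $2R$ strips of $k$ classes each. Hence at most $\delta N|X|$ crowded edges $(x,c)$ have $e_\beta(x)\ge\delta N$ for the strip $\beta$ containing $c$.

It remains to count the edges $(x,c)\in E$ with $e_\beta(x)<\delta N$. Fix $x$ and the parity of $c$. Considering the highest strip of this parity with $e_\beta(x)<\delta N$, we see that there are at most $\delta N+k$ such edges. The total number of crowded edges is thus at most $(3\delta N+2k)|X|\le4\delta N|X|$.
\end{proof}

We call an edge $(x,c)\in E$ \emph{correlated} if $\Phi_c(\lambda\cdot S_c(x))>\bar\Phi_c(S_c(x))+\delta$.

\begin{lemma}\label{lem:correlated}
At most $\delta N|X|$ edges are correlated.
\end{lemma}

\begin{proof}
Fix $\tilde x\in X$ and a strip $\beta(n,\pi)$ of classes. Put
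$$a_b=\ell_b(r_b(\tilde x))-\bar\ell_b(r_b(\tilde x))\in[-1,1].$$
For $v\in\{0,1\}$ we have $\ell_b(\tau'^{\,v}r_b(\tilde x))=\bar\ell_b(r_b(\tilde x))+(-1)^va_b$. Suppose that $(x,c)$ is a correlated edge with head $\tilde x$ and $c\in\beta(n,\pi)$. Then $s_{c,d}(x)=r_{c-d}(\tilde x)$ by Lemma \ref{lem:sections}(c), and so for some $n'\in J(n)$
$$\sum_{b\in\beta(n',1-\pi)}(-1)^{\lambda(c-b)}a_b>\delta k.$$
The numbers $a_b$ do not depend on $c$. By Lemma \ref{lem:correlation} there are at most $2q^3\le\delta k$ such classes $c$. We sum over $\tilde x$ and over the $2R$ strips.
\end{proof}

Next we choose a threshold $T\in[p'+3\delta,p'+4\delta]$. A strip $\beta$ is \emph{heavy at $x$} if $m_\beta(x)>T$. Let $(x,c)\in E$, with $c$ in the $n$-th block. We call this edge
\begin{itemize}
\item \emph{borderline} if $|m_{\beta(n,\pi)}(x)-T|\le2/k$ for some $\pi$;
\item \emph{isolated} if, for some $\pi$, the strip $\beta(n,\pi)$ is heavy at the head $\gamma_cx$, but no strip $\beta(n',\pi)$ with $n'\in J(n)$ is heavy there.
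\end{itemize}

\begin{lemma}\label{lem:threshold}
The threshold $T$ can be chosen so that at most $5\delta N|X|$ edges are borderline or isolated.
\end{lemma}

\begin{proof}
If $T$ is chosen uniformly at random, a given edge is borderline with probability at most $8/(k\delta)\le\delta$. Since $|E|\le N|X|$, for some $T$ at most $\delta N|X|$ edges are borderline.

Now fix a head and a parity $\pi$, and consider the indices $n$ which satisfy the condition in the definition of an isolated edge. No two of them differ by a number between $2$ and $q+1$. So any $q$ consecutive integers contain at most two of them, and at most $2R/q$ of them lie in $[0,R)$. There are two parities, and each block has $2k$ classes. Hence each vertex is the head of at most $8kR/q=4\delta N$ isolated edges.
\end{proof}

\subsection{Counting the remaining edges}

\begin{proof}[Proof of Proposition \ref{prop:density}]
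Fix $T$ as in Lemma \ref{lem:threshold}. Call an edge of $E$ \emph{regular} if it is not crowded, correlated, borderline or isolated. By Lemmas \ref{lem:crowded}, \ref{lem:correlated} and \ref{lem:threshold}, all but at most $10\delta N|X|$ edges are regular.

Let $(x,c)$ be regular, with $c$ in the $n$-th block. Two elements of a block differ by less than $2k$, so their difference is not in $D$. By Lemma \ref{lem:sections}(b), the load of each strip of this block changes by at most $2/k$ from $x$ to $\gamma_cx$. The edge is not borderline, so each of the two strips is heavy at both endpoints or at neither.

We let every regular edge distribute a total mass $1$. If neither strip of its block is heavy at its endpoints, it gives $\ell_c^+(r_c(x))$ to its tail and $\ell_c^-(r_c(\gamma_cx))$ to its head. Otherwise it gives $1$ to its tail. Fix $x\in X$ and $0\le n<R$. We claim that $x$ receives at most $2k(p'+4\delta)$ from the edges with class in the $n$-th block.

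Suppose that neither strip of this block is heavy at $x$. Then only the first rule contributes, and $x$ receives at most
$$k\,m_{\beta(n,0)}(x)+k\,m_{\beta(n,1)}(x)\le2kT\le2k(p'+4\delta).$$

Suppose that $\beta(n,\pi)$ is heavy at $x$. Then only the second rule contributes, and we have to count the regular edges $(x,c)$ with $c$ in the block. At most $k$ of them have $c\in\beta(n,\pi)$. Consider one with $c\in\beta(n,1-\pi)$. The strip $\beta(n,\pi)$ is heavy at $\gamma_cx$ and the edge is not isolated. So some $\beta(n',\pi)$ with $n'\in J(n)$ is heavy at $\gamma_cx$, and \eqref{eq:release} gives
$$\Phi_c(S_c(x))>T\ge p'+3\delta.$$
If $S_c(x)\notin U_c^1$ then, since the edge is not correlated,
$$\Phi_c(\lambda\cdot S_c(x))\le\bar\Phi_c(S_c(x))+\delta\le p'+3\delta,$$
and so $S_c(x)\in U_c^2$. Thus every regular edge $(x,c)$ with $c\in\beta(n,1-\pi)$ has $S_c(x)\in U_c$. These edges are not crowded, so there are at most $(\frac12+2\delta)k$ of them. Altogether $x$ receives at most $2k(\frac34+\delta)$. Since $p'\ge\frac34$, the claim follows.

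Summing over $x$ and $n$, we find at most $(p'+4\delta)N|X|$ regular edges. Therefore
$$|E|\le(p'+14\delta)N|X|\le p_jN|X|,$$
which completes the induction.
\end{proof}

We can now prove the first theorem of the introduction.

\begin{mainone}
There exist a compactly generated, second countable, totally disconnected, locally compact group $G$, elements $\tau,g\in G$ and a sequence $\kappa_n\to 1$ in $G$ such that
\begin{enumerate}
\renewcommand{\labelenumi}{\normalfont{(\alph{enumi})}}
\item each group $A_n=\langle \tau,g\kappa_n\rangle$ is elementary amenable, and
\item the subgroup $H=\langle\tau,g\rangle$ is discrete and non-amenable.
\end{enumerate}
In particular, the set of amenable closed subgroups of $G$ is not closed in $\Sub(G)$.
\end{mainone}

\begin{proof}
Take $\tau=\tau_1$ and $g=g_1$. By Lemma \ref{lem:topology}, $\kappa_n\to1$ and $H$ is discrete. Part (a) is Proposition \ref{prop:amenable} with $j=1$. For a finite set $F\subseteq H$, apply Proposition \ref{prop:density} to the set of all edges with both endpoints in $F$. It gives
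$$\sum_{c=0}^{N_1-1}|F\cap\gamma_c^{-1}F|\le\tfrac78N_1|F|.$$
So $H$ fails the F\o lner condition, which proves (b).

A point of a convex compact space fixed by $A_n$ under a continuous action of $\overline{A_n}$ is fixed by $\overline{A_n}$. Hence the closures $\overline{A_n}$ are amenable. The space $\Sub(G)$ is compact and metrizable, so a subsequence of them converges to a closed subgroup $A_\infty$. This subgroup contains $\tau$ and $g=\lim g\kappa_n$. It therefore contains the closed non-amenable subgroup $H$, and it is not amenable.
\end{proof}

\section{Invariant expectations and bounded cohomology}

Let $\rho$ be the action of $G$ on $L_\infty(G)$ by right translations, $(\rho(x)f)(z)=f(zx)$. We identify $L_\infty(G/H)$ with the algebra of $\rho(H)$-fixed elements.

\begin{definition}
An invariant expectation for the pair $(G,H)$ is a linear operator $M:L_\infty(G)\to L_\infty(G/H)$ such that
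\begin{enumerate}
\renewcommand{\labelenumi}{\normalfont{(\alph{enumi})}}
\item $M$ is positive,
\item $M(1_G)=1_G$, and
\item $M$ commutes with left translations by $G$.
\end{enumerate}
\end{definition}

Caprace and Monod proved that a closed subgroup $H$ of a locally compact group $G$ is relatively amenable if and only if such an operator exists \cite[Theorem 5]{cm}. It is amenable if and only if $M$ can be chosen to be $L_\infty(G/H)$-linear \cite[Theorem 6]{cm}. They also observed that relative amenability passes to Chabauty limits. We give the limiting argument in operator form, and then use the operator to average cocycles, as in \cite{dn}.

\begin{maintwo}
The pair $(G,H)$ of Theorem \ref{thm:limit} admits an invariant expectation. Thus $H$ is relatively amenable in $G$, but not amenable. Moreover, the restriction map $H^m_{cb}(G,\E)\to H^m_b(H,\E)$ is zero for every dual $G$-module $\E$ and every $m\ge1$.
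\end{maintwo}

\begin{proof}
Let $\mathfrak m_n$ be a left invariant mean on $\ell_\infty(A_n)$. Define an operator $M_n$ on $L_\infty(G)$ by
$$\langle M_nf,\psi\rangle=\mathfrak m_n\big(x\mapsto\langle\rho(x)f,\psi\rangle\big),\qquad\psi\in L_1(G).$$
It is positive and unital, it commutes with left translations, and $\rho(x)M_n=M_n$ for $x\in A_n$. The contractions of $L_\infty(G)$ form a compact set for pointwise weak-* convergence. Let $M$ be a cluster point of the sequence $M_n$. Then $M$ satisfies (a), (b) and (c), and $\rho(\tau)M=M$. Denote by $\rho(x)_*$ the preadjoint of $\rho(x)$. We have
\begin{align*}
|\langle\rho(g)M_nf-M_nf,\psi\rangle|&=|\langle(\rho(g)-\rho(g\kappa_n))M_nf,\psi\rangle|\\
&\le\Vert f\Vert_\infty\,\Vert\rho(g)_*\psi-\rho(g\kappa_n)_*\psi\Vert_1,
\end{align*}
which tends to $0$ because translation is continuous on $L_1(G)$. So $\rho(g)M=M$, and $M$ is an invariant expectation for $(G,H)$.

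Let $\mathcal U$ be the space of bounded functions on $G$ whose left translates depend norm-continuously on the translating element. By (c), $M$ preserves $\mathcal U$. Hence $\mathfrak m(f)=(Mf)(1)$ is a mean on $\mathcal U$. It is invariant under left translations by $H$, since $(Mf)(h^{-1})=(Mf)(1)$ for $h\in H$.

Let $\E$ be a dual $G$-module with predual $\E_*$. Since $K$ is compact, every class in $H^m_{cb}(G,\E)$ is represented by a bounded, $G$-equivariant, homogeneous cocycle $\omega:G^{m+1}\to\E$ which is right $K$-invariant in each variable \cite[Theorem 7.4.5]{monod}. Fix $h_1,\dots,h_m\in H$ and $\xi\in\E_*$. For $z$ in the open subgroup $\bigcap_ih_iKh_i^{-1}$ we have
$$\langle\omega(zx,h_1,\dots,h_m),\xi\rangle=\langle\omega(x,h_1,\dots,h_m),z^{-1}\xi\rangle.$$
So the function $x\mapsto\langle\omega(x,h_1,\dots,h_m),\xi\rangle$ belongs to $\mathcal U$, and we may define $\phi:H^m\to\E$ by
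$$\langle\phi(h_1,\dots,h_m),\xi\rangle=\mathfrak m\big(x\mapsto\langle\omega(x,h_1,\dots,h_m),\xi\rangle\big).$$
The cochain $\phi$ is bounded, and it is $H$-equivariant because $\mathfrak m$ is $H$-invariant. We apply $\mathfrak m$, in the variable $x$, to the cocycle identity
$$\omega(h_0,\dots,h_m)=\sum_{i=0}^m(-1)^i\omega(x,h_0,\dots,\widehat{h_i},\dots,h_m).$$
This shows that the restriction of $\omega$ to $H$ is the coboundary of $\phi$.
\end{proof}

\section{Concluding remarks}

\subsection{Exactness}

In a group which is amenable at infinity, every relatively amenable subgroup is amenable \cite[Theorem 2(b)]{cm}. A second countable locally compact group is amenable at infinity if and only if it is exact \cite{bcl}. Theorem \ref{thm:expectation} therefore has the following consequence.

\begin{proposition}
The group $G$ is not exact.
\end{proposition}

This example of a non-exact group is obtained without small cancellation theory. Its non-discreteness is essential to the argument, which does not produce a non-exact discrete group.

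\subsection{Smaller approximating subgroups}

Caprace and Monod also ask whether the amenable subgroups of Neretin's group form a closed set, and whether the locally elliptic subgroups of a locally compact group do \cite[Section 1]{cm-problems}. We settle neither question. Each group $\overline{A_n}$ contains the discrete infinite cyclic group $\langle\tau\rangle$, so it is not locally elliptic. This is tied to our proof of amenability, which rests on the height function in Lemma \ref{lem:wreath}.

\begin{question}
Can a sequence of compact subgroups of a totally disconnected locally compact group converge to a non-amenable subgroup?
\end{question}

\end{document}
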